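\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\AA{{\mathbb A}}\def\CC{{\mathbb C}}\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}\def\XX{{\mathbb X}}\def\ZZ{{\mathbb Z}}
\def\Qb{\overline{\mathbb Q}}\def\one{\mathbf 1}
\def\af{{\mathfrak a}}\def\gf{{\mathfrak g}}\def\nf{{\mathfrak n}}\def\sg{{\mathfrak s}}
\def\Ecal{{\mathcal E}}\def\Hcal{{\mathcal H}}\def\Kcal{{\mathcal K}}
\def\Lcal{{\mathcal L}}\def\Mcal{{\mathcal M}}\def\Ycal{{\mathcal Y}}
\def\sM{{\mathsf M}}\def\sN{{\mathsf N}}\def\sT{{\mathsf T}}\def\sB{{\mathsf B}}
\def\bb{\mathrm{bb}}\def\bs{\backslash}\def\pt{\bullet}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Un}{U}\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\vol}{vol}
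\DeclareMathOperator{\reg}{reg}\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cs}{cs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{cremarks}[theorem]{Concluding remarks}

\begin{document}

\title[Borel classes of cusp forms]{Borel classes of cusp forms and associated extensions of adjoint motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be a conjugate self-dual cohomological cuspidal representation of $\GL_n$ over an imaginary quadratic field, with Hodge--Tate weights at least $2r$ apart for some integer $r\ge 2$. Then $L(s,\sigma\times\sigma^\vee)$ vanishes to order $n$ at $s=1-r$. We construct the $n$ extensions of motives that Beilinson's conjecture calls for and show that they come from $K_{2r-1}$. Up to an algebraic factor and an explicit power of $\pi$, their regulator determinant is the leading coefficient of the $L$-function divided by two critical Asai values. The extensions are found at the deepest cusps of a Baily-Borel compactification and are cut out by Goresky-Pardon Chern classes. On the way we prove an analogue of Borel's regulator theorem for cusp forms on $\GL_n$ that needs no self-duality.
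\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be an imaginary quadratic field and $\sigma$ a cohomological cuspidal automorphic representation of $\GL_n$ over $F$. No integer is critical for $L(s,\sigma\times\sigma^\vee)$. According to Beilinson \cite{Be}, its value at an integer $r\ge2$ should therefore be governed by extensions of the unit motive by the $r$th Tate twist of the adjoint motive of $\sigma$. In this paper we construct such extensions, as many as are predicted, and compute their regulator. We do this for every $n$, provided that $\sigma$ is conjugate self-dual and that $2r$ does not exceed the smallest difference $\gamma$ of two Hodge--Tate weights of $\sigma$.

Our point of departure is the case of a zeta function. Borel \cite{Bo} expressed the zeta values of a number field through the periods of certain invariant forms on the locally symmetric spaces of the general linear group. Looijenga \cite{L1} showed that in the stable cohomology of the Satake compactification of $\mathcal A_g$, these Borel classes and the odd Chern characters of the Hodge bundle make up nonsplit Tate extensions, whose periods are the odd zeta values. So the interior of that compactification supplies a motive, and the link of its deepest cusp supplies the extensions of that motive. One would like to know whether this is peculiar to Tate motives or whether, as Harder \cite{Ha} has proposed, the boundary of a Shimura variety is a general source of the extensions that $L$-functions ask for. We have two principal results in this direction.

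The first is topological and holds for any $\sigma$. We replace the trivial representation of $\GL_d$ by the Speh representation of $\GL_{nd}$ built from $d$ copies of $\sigma$. For $2\le r\le d\le\gamma/2$ it carries $n$ analogues of the Borel class of degree $2r-1$. Theorem \ref{thm:borel} says that their span is defined over $\Qb$ and that their period determinant $R_r$ satisfies
\[
L(r,\sigma\times\sigma^\vee)\sim \pi^{n^2(r-1)}\,c(\sigma)\,R_r ,
\]
with $c(\sigma)$ independent of $r$. Here $\sim$ means equality up to a nonzero algebraic factor.

The second, Theorem \ref{thm:main}, says that for conjugate self-dual $\sigma$ the number $R_r$ is a Beilinson regulator. In the intersection cohomology of a unitary Shimura variety we find a pure motive $\sM$ whose Galois representation is, up to semisimplification, the adjoint of that of $\sigma$. For $2\le r\le\gamma/2$ we construct an $n$-dimensional space $\Kcal_r\subseteq\Ext^1(\one,\sM(r))$ of extensions that come from $K_{2r-1}$ of a smooth projective variety. The regulator maps $\Kcal_r\otimes\CC$ isomorphically onto Deligne cohomology, and the leading coefficient at $1-r$ is
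\begin{equation}\label{eq:main}
L^*(1-r,\sigma\times\sigma^\vee)\sim
\frac{L(1,\sigma,\mathrm{As}^-)}{\pi^{n(n+1)/2}}\cdot
\frac{L(2,\sigma,\mathrm{As}^+)}{\pi^{n(n+1)}}\cdot
\frac{\vol(\Kcal_r)}{\pi^{n^2(r-1)}} .
\end{equation}
The first two factors are critical values. They stand where Beilinson's formula has a period of the pure motive $\sM$. That they equal this period is a matter of Deligne's conjecture, which we do not prove; see the concluding remarks.

The proofs rest on three observations. The residual representations that we use behave at infinity like the trivial representation of a product of $n$ smaller groups, so that Chern--Weil theory can be done one factor at a time (Section \ref{sect:2}). The constant term of a Speh representation defines a coproduct over $\Qb$, and the Borel classes are its primitive elements (Section \ref{sect:3}). Finally, the degree in which the extension lives contains much more than the adjoint motive, and Hecke operators do not separate the pieces. A commutator of a Goresky-Pardon Chern character with the dual Lefschetz operator picks out the right one (Section \ref{sect:4}).

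\medskip
Here is how this relates to earlier work. For $n=2$ the motives are essentially symmetric squares of modular forms, for which Beilinson's method applies \cite{Be,BrC}. That method and its descendants produce one class for each $L$-function. Apart from Borel's theorem, we know of no earlier regulator formula for $L$-functions that have a zero of arbitrarily high order and do not factor into functions with simple zeros. The paper \cite{ABH} describes the present state of the case of order two.

Chern classes extended by units occur in the cohomology of Hilbert modular varieties \cite{Ca,DS,Si}, and Harder's proposal is studied for Picard surfaces in \cite{BC}. It is reported in \cite{L1} that Nair had also determined the Tate extensions for $\mathcal A_g$, with the help of Franke's work. At $s=1$, the adjoint and Asai values are related to cuspidal cohomology in \cite{BR,GHL}. The idea that motivic cohomology of the adjoint motive should be visible in the cohomology of an arithmetic group is due to Prasanna and Venkatesh \cite{PV}, whose conjecture concerns the twist $r=1$. We follow them in measuring regulators with a polarization. Our use of a finite place to discard Eisenstein cohomology is borrowed from the theory of $S$-arithmetic groups \cite{BFG}, and the use of commutators with the dual Lefschetz operator is in the spirit of \cite{LL}.

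\section{Residual representations and invariant forms}\label{sect:2}

We fix $F\subset\Qb\subset\CC$. The word \emph{algebraic}, applied to a vector, a cohomology class or a linear map, means defined over $\Qb$. Let $n\ge2$ and let $\sigma$ be a unitary cuspidal representation of $\GL_n(\AA_F)$ with $\sigma_\infty$ induced from $\prod_i(z_i/\bar z_i)^{a_i}$, where $a_1>\dots>a_n$ all lie in $\ZZ$ or all in $\frac12+\ZZ$. Up to a power of $|\det|$ these are the cohomological representations, and $\sigma_f$ is defined over $\Qb$ \cite{Cl}. We put $\gamma=\min_i(a_i-a_{i+1})$.

Let $S$ be a finite set of primes that contains those at which $F$ or $\sigma$ ramifies and at least two others. We write $L(s)$ for $L(s,\sigma\times\sigma^\vee)$ with the factors at $S$ and $\infty$ removed, and $L^*(1)$ for its residue at $1$. The missing finite factors have nonzero algebraic values at positive integers.

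If $\sigma^c\cong\sigma^\vee$, then $L(s)=L^+(s)L^-(s)$ is the product of the two Asai functions. One of them has a simple pole at $1$ and the other is finite and nonzero there. After twisting $\sigma$ by a Hecke character, which does not change $L(s)$, we may assume that the pole belongs to $L^+$. The $a_i$ are then integers \cite[Theorems 2.4.10 and 2.5.4]{Mok}. We call such a $\sigma$ \emph{polarized}.

\subsection*{The residues}
We treat two cases together.
\begin{itemize}
\item The \emph{linear case}: $G$ is $\GL_{nd}$ over $F$, viewed as a group over $\QQ$, with $d\le\gamma$. We put $\lambda^\circ=(\frac{d-1}2,\frac{d-3}2,\dots,\frac{1-d}2)$.
\item The \emph{unitary case}: $\sigma$ is polarized and $G$ is the quasi-split group $\Un(nd,nd)$ of $F/\QQ$, with $2d\le\gamma$. We put $\lambda^\circ=(d-\frac12,\dots,\frac32,\frac12)$.
\end{itemize}
Let $P_0=M_0N_0$ be the standard parabolic subgroup with Levi factor $(\GL_{n/F})^d$. Let $I(\lambda)$ be the representation unitarily induced from $\bigotimes_k\sigma|\det|^{\lambda_k}$, where $\sum\lambda_k=0$ in the linear case. The simple roots are $x=\lambda_k-\lambda_{k+1}$ and, in the unitary case, $x=2\lambda_d$. By the \emph{residue} of a function of $\lambda$ we mean the value at $\lambda^\circ$ of its product with $\prod_x(x-1)$.

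Besides $G$ itself, we consider the parabolic subgroups $R=MN\supseteq P_0$ whose Levi factor is a product $\prod_j\GL_{nd_j/F}$.

\begin{lemma}\label{lem:residue}
The residues of the Eisenstein series of $I(\lambda)$ form an irreducible representation $\Pi$ in the discrete spectrum, the Langlands quotient of $I(\lambda^\circ)$. In the linear case we denote it by $\Sigma_d$. The constant term along $P_0$ embeds $\Pi$ in $I(-\lambda^\circ)$. The constant term along $R$ embeds it in $\Ind_R\Pi^M$, where $\Pi^M=\bigotimes_j\Sigma_{d_j}|\det|^{t_j}$ and $t_j$ is the mean of the $j$th block of $-\lambda^\circ$.
\end{lemma}

\begin{proof}
We use the general theory of \cite{MW2}. The only cuspidal component of the Eisenstein series of $f$ is its constant term $\sum_w\Mcal(w,\lambda)f$ along $P_0$. Outside $S$, the operator $\Mcal(w,\lambda)$ contributes a factor for each positive root $x$ that $w$ makes negative. This factor is $L(x)/L(x+1)$ if $x=\lambda_k\pm\lambda_l$ and $L^+(x)/L^+(x+1)$ if $x=2\lambda_k$. At $\lambda^\circ$ the simple roots have the value $1$ and the other positive roots are at least $2$.

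The local components of $\sigma$ are generic and unitary, so their exponents are less than $\frac12$ in absolute value \cite{JS}. Hence $I(\lambda^\circ)$ is a standard module at every place, and the local intertwining integrals converge near $\lambda^\circ$. It follows that the residue exists and that only the longest element $w_0$ contributes to its constant term. The image of the residue of $\Mcal(w_0,\lambda)$ is the Langlands quotient, and the exponent $-\lambda^\circ$ meets the criterion for square integrability. Finally, $\Mcal(w_0,\lambda)$ has the long intertwining operator of $M$ as its last factor. So the constant term along $R$ has the same cuspidal component as a residue on $M$, and is equal to it.
\end{proof}

Choose a $\Qb$-structure on $\sigma_f$, and call a vector of $\sigma_\infty$ algebraic if it is a polynomial function on $\Un(n)$ with algebraic coefficients. This gives $\Qb$-structures on $\sigma$, on $I(\pm\lambda^\circ)$, and through the constant term on $\Pi=\Pi_\infty\otimes\Pi_f$. We normalize Petersson products by means of an invariant metric on the symmetric space that is defined over $\Qb$. Maximal compact subgroups get volume one, and in the linear case we divide out the central $\RR_{>0}$. An invariant hermitian form on $\Pi$ is unique up to a scalar. So there is a positive number $\varpi(\Pi)$ such that the Petersson products of algebraic vectors lie in $\varpi(\Pi)\Qb$.

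\begin{lemma}\label{lem:norm}
We have
\[
\varpi(\Sigma_d)\sim\pi^{-n^2d(d-1)/2}\,\varpi(\sigma)^d\,\frac{L(2)\cdots L(d)}{L^*(1)^{d-1}} .
\]
In the unitary case with $d=1$ we have $\varpi(\Pi)\sim\pi^{-n(n+1)/2}\varpi(\sigma)L^-(1)L^+(2)/L^*(1)$.
\end{lemma}

\begin{proof}
Write $Ef$ for the residue of the Eisenstein series and $\Mcal f$ for its constant term. Let $e$ be the number of restricted roots of $G(\RR)$ in $N_0$, and let $c$ be $\pi^e$ times the residue of the product of the $L$-factors above. We claim that $c^{-1}\Mcal$ is algebraic.

At a finite place the local operator is a rational function of $\lambda$, and the proof of this \cite[IV.1]{Wa} works over $\Qb$. At infinity it is a composite of $e$ operators of rank one. For a complex root such an operator is given on algebraic vectors by integrals $\int_\CC|z|^{2a}(1+|z|^2)^{-u}$ with $a\in\ZZ_{\ge0}$ and $u\in\frac12\ZZ$. For a long root of the unitary group it is given by integrals over $\RR$ of rational functions with poles at $\pm\sqrt{-1}$, because $a_i\in\ZZ$ and $2\lambda_k^\circ$ is odd. All these integrals lie in $\pi\Qb$. The identification of $w_0(\sigma^{\otimes d})$ with $\sigma^{\otimes d}$ is an involution and is proportional to an algebraic map, hence is algebraic. This proves the claim.

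Langlands' formula \cite[Lemma 4.2]{Ar} says that the inner product of two Eisenstein series truncated at $T$ is, up to an algebraic constant,
\[
\sum_{w,w'}\frac{e^{\langle w\lambda+w'\bar\lambda',T\rangle}}{\prod_\alpha\langle w\lambda+w'\bar\lambda',\alpha^\vee\rangle}\,
\langle\Mcal(w,\lambda)f,\Mcal(w',\lambda')f'\rangle ,
\]
where $\alpha$ runs over the simple roots. The residue in $\lambda'$ retains only $w'=w_0$. If we then take the residue in $\lambda$ and let $T$ tend to infinity, the terms with $w\ne1$ tend to zero. So $\langle Ef,Ef\rangle\sim\langle f,\Mcal f\rangle$ whenever $Ef\neq0$. Taking $cf$ algebraic, we get $\varpi(\Pi)\sim c^{-1}\varpi(\sigma)^d$.

In the linear case $e=n^2d(d-1)/2$ and the $L$-factors telescope to $L^*(1)^{d-1}/L(2)\cdots L(d)$. In the unitary case with $d=1$ we have $e=n(n+1)/2$, and the residue of $L^+$ is $L^*(1)/L^-(1)$.
\end{proof}

\subsection*{Invariant forms on a subgroup}
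In this subsection all groups are real. Let $K\subset G$ be the standard maximal compact subgroup and $\XX=G/K$. Let $B=T_cAN_B\subseteq P_0$ be the standard Borel subgroup, with $T_c=B\cap K$. The torus $T_cA$ has complex coordinates $z_{k,i}$, $1\le k\le d$, $1\le i\le n$. The archimedean component $I_\infty$ of $I(-\lambda^\circ)$ is induced from
\[
\chi=\prod_{k,i}(z_{k,i}/\bar z_{k,i})^{a_i}\,(z_{k,i}\bar z_{k,i})^{-\lambda_k^\circ}.
\]
Let $J$ be the centralizer of the subtorus $\Un(1)^n\subseteq T_c$ on which $z_{k,i}$ is independent of $k$. So
\[
J=\GL_d(\CC)^n\quad\text{or}\quad J=\Un(d,d)^n .
\]
We write $\XX_J\subseteq\XX$ for its symmetric space and $R_J$ for $R\cap J$. Fix an element $h$ of the complexified Lie algebra of $\Un(1)^n$ with real weights $h_1>\dots>h_n$.

Put $c_i=a_i-d(n+1-2i)/2$ in the linear case and $c_i=a_i-d(n+1-2i)$ in the unitary case. Our bound on $d$ says that $c_1\ge\dots\ge c_n$. So $G$ has an irreducible finite-dimensional representation $V$ whose lowest $h$-eigenspace is a line $\CC v$, on which $T_cA$ acts by $\prod(z_{k,i}/\bar z_{k,i})^{-c_i}$. In the linear case $V$ may involve a factor $(\det\cdot\overline{\det})^{1/2}$. In all cases the rational points of $G$ act over $\Qb$, and we take $v$ algebraic.

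Let $\sg$ be the complexified Lie algebra of $AN_B$, which is also the complexified tangent space of $\XX$. Decompose it as $\sg_+\oplus\sg_0\oplus\sg_-$ according to the sign of $h$, so that $\sg_0$ belongs to $\XX_J$. Put $q=\dim\sg_+$, and let $\Omega$ be the tensor product of $v$ with an algebraic generator of $\det\sg_+^*$. A $B_J$-invariant form $\beta$ on $\XX_J$ is a $T_c$-invariant element of $\bigwedge\sg_0^*$, and so $\Omega\wedge\beta\in\bigwedge\sg^*\otimes V$ is defined.

\begin{proposition}\label{prop:local}
{\rm(i)} The map $\beta\mapsto\Omega\wedge\beta$ identifies the complex of $B_J$-invariant forms on $\XX_J$, shifted by $q$, with $C^\pt(\gf,K;I_\infty\otimes V)$. Multiplication by a $G$-invariant form on $\XX$ corresponds to multiplication by its restriction to $\XX_J$. In the unitary case the Hodge bidegree is shifted by a constant.

{\rm(ii)} If $\beta$ is $R_J$-invariant, then $\Omega\wedge\beta$ has its values in $\Ind_R\Pi^M_\infty$. For $R=G$ we so obtain all the cochains of $\Pi_\infty$, and the norm of $\Omega\wedge\beta$ is a constant times that of $\beta$.

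{\rm(iii)} Let $R\ne G$ and let $\nf$ be the complexified Lie algebra of $N$. Then $C^\pt(\nf,V)$ has a direct summand $W$, defined over $\Qb$, concentrated in one degree and isomorphic to the coefficient module of $\Pi^M$. The projection on $W$ takes the cochain $\Omega\wedge\beta$ of {\rm(ii)} to $\Omega_M\wedge\beta|_{\XX_{M\cap J}}$, where $\Omega_M$ is the analogue of $\Omega$ for $M$. If $\beta$ is a pull-back from $\XX_{M\cap J}$, then $\Omega\wedge\beta$ has no other components.
\end{proposition}

\begin{proof}
(i) Evaluation at the identity identifies $C^\pt(\gf,K;I_\infty\otimes V)$ with the $T_c$-invariants in the Lie algebra complex $\bigwedge\sg^*\otimes V\otimes\chi\delta_B^{1/2}$, where $\delta$ denotes a modulus character. A root space of $N_B$ that is not in $J$ links two coordinates $z_{k,i}$ and $z_{l,j}$ with $i<j$. It contributes to $\sg_+$ one line, of $T_c$-weight $z_{k,i}/z_{l,j}$. Each such pair of coordinates is linked by one root space in the linear case and by two in the unitary case. So $T_c$ acts on $\det\sg_+$ by $\prod(z_{k,i}/\bar z_{k,i})^{a_i-c_i}$ and therefore fixes $\Omega$. Since $\sg_-$ is the conjugate of $\sg_+$, the group $A$ acts on $\det\sg_+$ by $(\delta_B/\delta_{B_J})^{1/2}$. As $|\chi|=\delta_{B_J}^{-1/2}$, it also fixes $\Omega$.

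The lowest eigenspace of $h$ in our complex is $\Omega\wedge\bigwedge\sg_0^*$. Its eigenvalue is zero, so it contains all $T_c$-invariants. In particular $d\Omega$ is, up to sign, the product of $\Omega$ with the character by which $\sg_0$ acts on it, and this is zero. For $\xi\in\sg_0^*$, the differentials of $\xi$ taken in $\sg$ and in $\sg_0$ differ by an element of $\sg_+^*\wedge\sg_-^*$, which $\Omega$ annihilates. So we have an isomorphism of complexes. For the same reason an invariant form acts through its restriction to $\sg_0$. The Hodge bidegree is read off from the center of $K$, which acts on $\Omega$ by a character.

(ii) By \cite[Theorem 6.16]{VZ}, $\Pi_\infty$ is the Vogan--Zuckerman module attached to $V$ and to the $\theta$-stable parabolic subalgebra defined by $h$, whose Levi subgroup is $J$. By \cite[Theorems 5.3 and 5.5]{VZ} it contains the $K$-type $\mu$ whose highest $h$-eigenspace is dual to the line of $\Omega$. Moreover its cochains, which are all closed, form a space of the same dimension as the $J$-invariant forms. The type $\mu$ occurs once in $I_\infty=\Ind_{T_c}^K\chi$.

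If $\beta$ is $J$-invariant, then $\Omega\wedge\beta$ is an eigenvector of $K\cap J$ of lowest $h$-weight. It therefore generates an irreducible $K$-module, dual to $\mu$. The corresponding cochain has its values in $\mu\subset\Pi_\infty$. The unitary norm on $\mu$ is a multiple of the $L^2$-norm on $K$, and this gives the assertion about norms. For general $R$, apply the same argument to $K\cap M$ and $\Pi^M_\infty$.

(iii) Put $\nf_+=\nf\cap\sg_+$ and let $\kappa$ be an algebraic generator of $\det\nf_+^*\otimes v$. It is an eigenvector of $M\cap J$ of lowest $h$-weight in $C^\pt(\nf,V)$. It is closed by the argument of (i). It is not exact, because no cochain of lower degree has this weight. So it generates an irreducible $M$-module $W$ of cocycles that injects into cohomology, and $W$ is a direct summand of the complex. Its lowest weight shows that it is the coefficient module of $\Pi^M$. With $\kappa$ in the role of $v$ we have $\Omega=\Omega_M$. The projection on $W$ discards precisely the terms of $\beta$ that involve $\nf^*$.
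\end{proof}

For $\phi\in\Pi_f$ and a $J$-invariant form $\beta$ we write $\omega(\beta,\phi)$ for the $V$-valued harmonic form $(\Omega\wedge\beta)\otimes\phi$. If $\beta$ is only $R_J$-invariant, the same expression is a form $\omega_R(\beta,\phi)$ on $R(\QQ)N(\AA)\bs G(\AA)/K$. For $J$-invariant $\beta$ it is the constant term of $\omega(\beta,\phi)$.

\section{Borel's theorem for a cusp form}\label{sect:3}

We are here in the linear case, and $\Ycal_d=G(\QQ)\bs G(\AA)/K\RR_{>0}$. The symmetric space of $\GL_d(\CC)$ consists of the positive hermitian matrices $Y$. Its invariant forms make up an exterior algebra on the Borel forms
\[
b_r=\Tr(Y^{-1}dY)^{2r-1},\qquad 1\le r\le d ,
\]
and $b_r=0$ for $r>d$. We write $b_r^{(i)}$ for this form on the $i$th factor of $\XX_J$. Let $\Hcal_d$ be the algebra of $J$-invariant forms modulo the ideal generated by $\sum_ib_1^{(i)}$, and let $\af_r$ be the span of the $b_r^{(i)}$ in it. Thus $\Hcal_d=\bigwedge(\af_1\oplus\dots\oplus\af_d)$, with $\dim\af_1=n-1$ and $\dim\af_r=n$ otherwise.

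For $d=1$, the classes $\omega(1,\phi)$ make up the $\sigma_f$-eigenspace of $H^q(\Ycal_1;V)$, which is defined over $\Qb$. From now on we give $\sigma_f$ the $\Qb$-structure so obtained. This fixes $\varpi(\sigma)$ up to an algebraic factor.

\begin{theorem}\label{thm:borel}
Let $2\le r\le d\le\gamma/2$ and let $\phi\in\Sigma_{d,f}$ be algebraic and nonzero. Then $\beta\mapsto[\omega(\beta,\phi)]$ embeds $\af_r$ in $H^{q+2r-1}(\Ycal_d;V)$ as a subspace defined over $\Qb$. The resulting $\Qb$-structure on $\af_r$ does not depend on $d$ or $\phi$. The determinant $R_r$ of $(b_r^{(1)},\dots,b_r^{(n)})$ with respect to an algebraic basis satisfies
\[
R_r\sim\pi^{-n^2(r-1)}\,\frac{\varpi(\sigma)}{L^*(1)}\,L(r).
\]
\end{theorem}

The proof uses Poincar\'e duality on all of $\Hcal_d$. In high degree this algebra need not inject into the cohomology of $\Ycal_d$, and so we first have to find a $\Qb$-structure on it in another way.

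\subsection*{The complement of the residual classes}
Let $d\le\gamma$. We take hyperspecial level outside $S$, enlarging $S$ if $\phi$ requires it, and infinite level at $S$. Let $\Gamma_d$ be the de Rham complex of $\Ycal_d$ with values in $V$, localized at the maximal ideal of the spherical Hecke algebra that belongs to $\Sigma_d$. We view it in the derived category of smooth representations of $G_S=\prod_{p\in S}G(\QQ_p)$. Singular cochains give it a model over $\Qb$. The forms of $\Sigma_d$ define a morphism
\[
i:C_d=\Hcal_d\otimes\Sigma_{d,S}[-q]\longrightarrow\Gamma_d ,
\]
where $C_d$ has zero differential. Up to quasi-isomorphism nothing changes if we do not divide by $\RR_{>0}$ and replace $\Sigma_d$ by $\Sigma_d[\log|\det|]$. In that version all $J$-invariant forms occur, and the multiples of $\sum_ib_1^{(i)}$ are exact. We use it for the analogous complexes $C_M\to\Gamma_M$ of a Levi subgroup.

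We need the following results of Franke \cite[Theorems 13, 14, 16 and 18]{Fr}. The cohomology of $\Ycal_d$ is computed by automorphic forms. These have a finite filtration whose quotients are sums of direct summands of modules $\Ind_R(\tau e^\nu\otimes\mathcal P)$. Here $\tau$ lies in the discrete spectrum of a Levi factor, $\operatorname{Re}\nu$ is dominant, and $\mathcal P$ is the space of polynomials on the Lie algebra of the split center of that Levi factor modulo that of $G$. The part with $\operatorname{Re}\nu=0$ computes the cohomology of the space $\Lcal$ of functions which, together with their derivatives, are square integrable up to a logarithmic factor.

By a \emph{cutting} we mean an ordered partition of the string $\{\frac{1-d}2,\dots,\frac{d-1}2\}$ into substrings $\Delta_1,\dots,\Delta_k$. If these have lengths $d_j$ and midpoints $t_j$, the cutting determines a parabolic subgroup $R$ and a representation $\bigotimes_j\Sigma_{d_j}|\det|^{t_j}$ of its Levi factor. By the classification of the discrete spectrum \cite{MW1} and strong multiplicity one \cite{JS}, the only $\tau e^\nu$ that survive our localization are those of the cuttings with $t_1>\dots>t_k$. So the cone of $i$ is filtered by complexes induced from the decreasing cuttings with $k\ge2$. Also, $C_d$ maps quasi-isomorphically to the localized complex of $\Lcal$.

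\begin{lemma}\label{lem:inj}
The map $H^j(i)$ is injective for $j\le q+2n(d-1)$.
\end{lemma}

\begin{proof}
Consider the complex of a decreasing cutting with $k\ge2$. By Frobenius reciprocity it is a relative Lie algebra complex of $R$. The Lie algebra of the split center $A_M$ of $M$ acts on it by operators that are homotopic to zero, so only the generalized eigenvalue zero contributes to cohomology. As in Proposition \ref{prop:local}, the cochains are of the form $\Omega\wedge\beta$ with coefficients in $\mathcal P$. But now $A_M$ acts on $\Omega$ by $\delta_{R_J}$. This can be compensated only if $\beta$ is divisible by the volume form of $N\cap J$. Since $\dim(N\cap J)\ge2n(d-1)$, the cone of $i$ has no cohomology below degree $q+2n(d-1)$.
\end{proof}

Let $u$ and $u'$ be places of $F$ over two primes of $S$ at which $\sigma$ is unramified. Write $G_u=\GL_{nd}(F_u)$.

\begin{lemma}\label{lem:ext}
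Suppose that a cutting is not increasing. Let $\tau$ be a locally finite representation of its Levi factor over $F_u$, all of whose irreducible subquotients have the supercuspidal support given by the cutting. Then $\Ext^\pt_{G_u}(\Sigma_{d,u},\Ind_R\tau)=0$. The same holds at $u'$.
\end{lemma}

\begin{proof}
Let $\sigma_u$ be induced from the unramified characters $\chi_1,\dots,\chi_n$. Then $\Sigma_{d,u}$ is a subquotient of the representation induced from the characters $\chi_i\circ\det$ of $\GL_d$. By the geometric lemma, each exponent of its minimal Jacquet module is a shuffle of the $n$ sequences $(\chi_i|\cdot|^t)_t$, each taken with $t$ increasing. The exponents of the $\chi_i$ are less than $\frac12$ in absolute value, so a character $\chi_i|\cdot|^t$ determines $t$. Hence no constituent of the Jacquet module of $\Sigma_{d,u}$ along $R$ has the supercuspidal support of $\tau$. Frobenius reciprocity and the action of the Bernstein center give the lemma.
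\end{proof}

\subsection*{An algebraic model for the residual classes}
For an increasing cutting, let $\res:\Hcal_d\to\bigotimes_j\Hcal_{d_j}$ be the restriction of forms to block diagonal matrices.

\begin{proposition}\label{prop:model}
For $d\le\gamma$ there are $\Qb$-structures on the graded spaces $\Hcal_d$ such that
\begin{enumerate}
\item[(a)] the map $\Hcal_d\otimes\Sigma_{d,S}\to H^{q+\pt}(\Ycal_d;V)$ is algebraic,
\item[(b)] the maps $\res$ and the element $1\in\Hcal_d$ are algebraic,
\item[(c)] the pairing $\int\omega\wedge\bar\omega'$ on $\Hcal_d\otimes\Sigma_{d,S}$ is algebraic.
\end{enumerate}
In {\rm(c)} we use an algebraic invariant hermitian form on $V$.
\end{proposition}

\begin{proof}
The complexes in question have bounded cohomology of finite length. So morphisms between them commute with extension of scalars from $\Qb$ to $\CC$. Write $\Sigma=\Sigma_{d,S}$.

(a) By Lemma \ref{lem:ext}, $i$ induces an isomorphism on $\Ext^\pt(\Sigma,-)$. So $\Ext^\pt(\Sigma,\Gamma_d)$ is a free module over the connected graded algebra $\Ext^\pt(\Sigma,\Sigma)$. Both are defined over $\Qb$, and we can choose a homogeneous algebraic basis. This basis defines an algebraic morphism $C'\to\Gamma_d$, where $C'$ is a sum of shifts of $\Sigma$. It factors uniquely through $i$, and $C'\to C_d$ is an isomorphism. We have thus a model of $C_d$ over $\Qb$ for which $i$ is algebraic. On cohomology it is the tensor product of the given structure on $\Sigma$ with a structure on $\Hcal_d$.

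(b) Let $R=MN$ belong to an increasing cutting. Restrict to the face of $R$ in the Borel--Serre boundary, apply the van Est isomorphism for $N$, and project on $W$. This defines an algebraic morphism $\Gamma_d\to\Ind_R\Gamma_M$, up to a shift; see for instance \cite[Chapter 4]{HR}. On forms it is the constant term followed by the projection. By Proposition \ref{prop:local}(iii) it restricts to a morphism $C_d\to\Ind_RC_M$ whose effect on cohomology is $\res$ tensored with the constant term.

The cone of $\Ind_RC_M\to\Ind_R\Gamma_M$ is filtered by complexes in which at least one block has been cut in decreasing order. Lemma \ref{lem:ext} applies to these. Hence
\[
\Hom(C_d,\Ind_RC_M[j])\longrightarrow\Hom(C_d,\Ind_R\Gamma_M[j])
\]
is an algebraic isomorphism for every $j$, and our morphism is algebraic. The constant term on $\Sigma$ is algebraic by definition, and so $\res$ is. For the finest cutting, $\res$ takes $1$ to $1\otimes\dots\otimes1$, which is algebraic by our normalization of $\sigma_f$.

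(c) Let $\dagger$ denote the complex conjugate of the smooth dual, shifted by $\dim\Ycal_d$. Poincar\'e duality identifies $\Gamma_d^\dagger$ with the localized complex of compactly supported forms. Forgetting supports is an algebraic morphism $\mathrm{can}:\Gamma_d^\dagger\to\Gamma_d$. The pairing in (c) identifies $C_d$ with $C_d^\dagger$. Let $\psi:C_d^\dagger\to C_d$ be the inverse, so that $\psi i^\dagger$ is the orthogonal projection on $\Sigma_d$.

This projection extends to $\Lcal$, because the exponents of $\Sigma_d$ are strictly negative. It is then inverse to the quasi-isomorphism from $C_d$ to the localized complex of $\Lcal$. As $\mathrm{can}$ factors through that complex, we find
\[
\mathrm{can}=i\,\psi\,i^\dagger .
\]
This is a linear equation for $\psi$ with algebraic coefficients, so it has an algebraic solution $\psi_0$. Now apply the functor
\[
\Phi=\Sigma_{d,u'}^\vee\otimes^{\mathbf L}_{G_{u'}}\mathbf R\!\Hom_{G_u}(\Sigma_{d,u},-).
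\]
Its two constituents commute. By Lemma \ref{lem:ext} at $u$ it turns $i$ into an isomorphism. By the dual of that lemma at $u'$ it turns $i^\dagger$ into an isomorphism. Hence $\Phi(\psi-\psi_0)=0$. Both $C_d$ and $C_d^\dagger$ are sums of shifts of $\Sigma$, and the matrix entries of $\psi-\psi_0$ between equal shifts are scalars. They vanish, because $\Phi(\Sigma)\ne0$. So $\psi$ and $\psi_0$ agree on cohomology.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:borel}}
Injectivity follows from Lemma \ref{lem:inj}, since $2r-1\le2n(d-1)$.

Now let $1\le d\le\gamma/2$. For $d<d'\le\gamma$, the surjection $\Hcal_{d'}\to\Hcal_d$ is a component of $\res$ and so is algebraic. The map $\res:\Hcal_{2d}\to\Hcal_d\otimes\Hcal_d$ takes $b_r^{(i)}$ to $b_r^{(i)}\otimes1+1\otimes b_r^{(i)}$. It thus factors through the standard coproduct of the exterior algebra $\Hcal_d$, and this coproduct is algebraic. Its space of primitive elements of degree $2r-1$ is $\af_r$. So $\af_r$ is defined over $\Qb$, and its $\Qb$-structure does not depend on $d$. Together with Proposition \ref{prop:model}(a) this proves the first two assertions.

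Define $R_1$ in the same way as $R_r$, using $b_1^{(1)},\dots,b_1^{(n-1)}$. Let $\beta_{\rm top}$ be the product of all the forms that we have used as bases of $\af_1,\dots,\af_d$. The iterated reduced coproduct takes a product of primitive elements to their alternating tensor. So a product of algebraic primitive elements is algebraic, and in particular $\beta_{\rm top}/R_1\cdots R_d$ is algebraic. By Proposition \ref{prop:model}(b) and (c),
\[
\int\omega(\beta_{\rm top},\phi)\wedge\overline{\omega(1,\phi)}\ \in\ R_1\cdots R_d\,\Qb .
\]
The Hodge star operator is algebraic on $\bigwedge\sg^*\otimes V$ and preserves the cochains of $\Sigma_{d,\infty}$. It therefore takes $\omega(1,\phi)$ to a nonzero algebraic multiple of $\omega(\beta_{\rm top},\phi)$. So the integral is a nonzero algebraic multiple of $\|\omega(1,\phi)\|^2$, and $R_1\cdots R_d\sim\varpi(\Sigma_d)$. Hence $R_r\sim\varpi(\Sigma_r)/\varpi(\Sigma_{r-1})$, and Lemma \ref{lem:norm} gives the formula. \qed

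\section{Chern characters acting on the adjoint motive}\label{sect:4}

From here on $\sigma$ is polarized and we are in the unitary case, with $d=m\le\gamma/2$. So $J=\Un(m,m)^n$ and $q=n^2m^2-nm^2$. The standard Hodge bundle on the domain of $\Un(m,m)$ has rank $m$ and an invariant metric. If $\Theta$ is its curvature, we put
\[
p_k=\Tr(-\Theta)^k .
\]
This is $(2\pi\sqrt{-1})^kk!$ times the $k$th Chern character form. The invariant forms on the domain make up a copy of the cohomology ring of the Grassmannian of $m$-planes in $\CC^{2m}$, and the $p_k$ are the power sums in it. We write $p_k^{(i)}$ for this form on the $i$th factor of $\XX_J$.

\subsection*{The motive}
We pass to the similitude group $\GU=\Un\rtimes\mathbb G_m$ and extend $V$ to an algebraic representation of it. We extend the inducing data by letting $\mathbb G_m(\AA)$ act through a power of the norm. The exponent is the rational number for which the scalars $\RR_{>0}$ act trivially on $\Pi_\infty\otimes V$. The residues then form an extension of $\Pi$ to $\GU(\AA)$, which we still call $\Pi$.

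Let $X$ be the Shimura variety of $\GU$ over $F$, at a neat level for which $\Pi_f$ has nonzero invariants. It has dimension $n^2m^2$. Let $j:X\to X^\bb$ be its Baily-Borel compactification and put $IH^\pt=IH^\pt(X^\bb;V)$.

By a motive we mean a Nori motive over $F$ with coefficients in $\Qb$. The local system $V$ is cut out of a power of the universal abelian scheme by algebraic correspondences \cite{An}. Nori motives have six operations and a weight filtration, compatible with their $\ell$-adic and Hodge realizations, and the pure ones are semisimple \cite{IM,Tu}. In particular $IH^k$ is a pure motive, and so is the multiplicity space $IH^k[\Pi_f]$ of $\Pi_f$ in it. We regard the Betti realization of $\one(1)$ as $2\pi\sqrt{-1}\,\Qb$, so that a Tate twist does not change the underlying complex vector space.

By the Zucker conjecture, in the form proved in \cite{L2}, $IH^\pt$ is the space of square integrable harmonic forms, with its Hodge decomposition. Let $\Ecal$ be one of the two summands of rank $nm$ of the Hodge bundle of $X$. A power of $\det\Ecal$ extends to an ample bundle on $X^\bb$. Together with the intersection pairing this polarizes $IH^k$. We normalize the polarization so that its Hodge metric is the $L^2$-metric for the K\"ahler form $c_1(\Ecal)$.

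For an embedding $\Qb\to\Qb_\ell$, let $\rho$ be the Galois representation attached to $\sigma$, or to its algebraic twist \cite{CH}. Put
\[
\sT=IH^q[\Pi_f],\qquad\sN=IH^{q+2}[\Pi_f],\qquad\sM=\sN^\vee\otimes\sT(-1).
\]

\begin{proposition}\label{prop:motive}
The motive $\sT$ has rank one. The motive $\sM$ is pure of weight zero, and its $\ell$-adic realization has the same semisimplification as $\rho\otimes\rho^\vee$. Its Hodge types are $(a_i-a_j,a_j-a_i)$, $1\le i,j\le n$. The vectors
\[
y_i=\omega(p_1^{(i)},\cdot)\otimes\omega(1,\cdot)^{-1},\qquad 1\le i\le n,
\]
form an orthogonal basis of $(\sM^\vee)^{0,0}$ and have algebraic lengths.
\end{proposition}

\begin{proof}
A discrete automorphic representation of $\Un(nm,nm)$ with finite part $\Pi_f$ has the Arthur parameter $\sigma\boxtimes[2m]$. By \cite[Theorem 2.5.2 and \S8.4]{Mok} and \cite{AMR}, it has multiplicity one and its real component lies in the Adams--Johnson packet. (The results on which \cite{Mok} was conditional are supplied by \cite{AG,HD}.) That packet consists of the Vogan--Zuckerman modules with Levi subgroup $\prod_i\Un(m_i,2m-m_i)$, where $\sum m_i=nm$. The cohomology of such a module begins in degree $n^2m^2-\sum m_i(2m-m_i)$. This is at least $q$, with equality only for $\Pi_\infty$.

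An equivariant map from $\Pi_f$ to harmonic forms for $\GU$ is determined by its restriction to the identity component of the Shimura variety, and hence by its restriction to the unitary group. So $IH^k[\Pi_f]$ is zero for $k<q$, and $\sT$ is spanned by $\omega(1,\cdot)$.

Morel \cite[Theorem 7.2.2]{Mo} computes the traces of the powers of Frobenius on $\sum_k(-1)^kIH^k[\Pi_f]$ at almost all primes. They are a constant times the traces of the Satake parameter of $\Pi$ in the representation defined by the Shimura datum, plus terms from discrete representations of proper iterated endoscopic groups that transfer to $\Pi$. There are no such terms here. Indeed, by \cite{Mok} they would split the string $\{m-\frac12,\dots,\frac12-m\}$ into at least two strings centered at zero.

Let $\alpha_1,\dots,\alpha_n$ be the Satake parameters of $\sigma$ at a place of $F$ over a split prime $p$. They have absolute value one \cite{Cl2}. Up to a common factor and a common multiplicity, the Frobenius eigenvalues are then the products of $nm$ of the $2nm$ numbers $\alpha_ip^t$, $t=\pm\frac12,\dots,\pm(m-\frac12)$, or the inverses of these products. Purity sorts them by degree. The smallest absolute value occurs for a single product, which belongs to $\sT$, so the common multiplicity is one. The next absolute value occurs for $n^2$ products, whose ratios to the first are the $p\alpha_i/\alpha_j$. These belong to $\sN$.

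The Chebotarev theorem now gives the Galois representation of $\sM$. The Hodge--Tate weights of $\rho$ and the comparison theorem of $p$-adic Hodge theory give its Hodge types. In particular $\dim\sM^{0,0}=n$. The forms $p_1^{(i)}/2\pi\sqrt{-1}$ are orthogonal and have algebraic length for the metric $c_1(\Ecal)$, so the last assertion follows from Proposition \ref{prop:local}.
\end{proof}

\subsection*{Moving the motive to higher degree}
The bundle $\Ecal$ need not extend to $X^\bb$, but its Chern classes do. This is enough to let them act on $IH^\pt$.

\begin{lemma}\label{lem:gp}
For $k\ge1$ there is a morphism of motives $P_k:IH^\pt\to IH^{\pt+2k}(k)$ that commutes with the Hecke operators and takes $\omega(\beta,\phi)$ to $\omega(\sum_ip_k^{(i)}\wedge\beta,\phi)$.
\end{lemma}

\begin{proof}
Consider the Goresky-Pardon lift of $\mathrm{ch}_k(\Ecal)$ to $H^{2k}(X^\bb;\CC)$ \cite{GP}. By \cite[Theorem 4.1]{L1}, its pull-back to a toroidal resolution is the Chern character of the canonical extension of $\Ecal$. The kernel of this pull-back map is $W_{2k-1}$. So the image of the lift in $\mathrm{gr}^W_{2k}H^{2k}(X^\bb)$ is given by a morphism from $\one(-k)$. Since $IH^\pt$ is pure, the cup product action of $H^{2k}(X^\bb)$ on it factors through $\mathrm{gr}^W_{2k}$. We let $P_k$ be $k!$ times the resulting morphism.

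It remains to compare this with multiplication by the invariant Chern form; the argument is Zucker's \cite{Zu}. The lift is the class of a Chern form that is, near each stratum, pulled back along the retraction onto that stratum. Forms with this property resolve the constant sheaf on $X^\bb$ and are bounded for the invariant metric. So they act on the sheaves of $L^2$-forms, and this action induces the cup product.

The connection that defines the lift \cite[\S3]{L1} is glued by a partition of unity with the same property. Its local pieces can be taken invariant under the subgroup $P^\ell$ of \emph{loc.\ cit.}, which is transitive on the fibers of the retraction. As $X^\bb$ is compact, this connection has bounded curvature and differs from the invariant one by a bounded form. The two Chern forms therefore differ by the differential of a bounded form, and they act in the same way on $L^2$-cohomology. Proposition \ref{prop:local}(i) finishes the proof.
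\end{proof}

The operator $P_1$ is a Lefschetz operator. Let $\Lambda$ be the operator that completes it to an $\mathfrak{sl}_2$-triple with the standard grading. It is given by the primitive decomposition and so is a morphism of motives. Hence so is
\[
\iota_r=[\Lambda,P_r]:\ \sN(1-r)\longrightarrow IH^{q+2r}[\Pi_f].
\]
We call a $J$-invariant form \emph{decomposable} if it is a sum of products of two such forms of positive degree.

\begin{lemma}\label{lem:comm}
For $2\le r\le m$ we have $\iota_r\,\omega(p_1^{(i)},\phi)=\omega(\beta_i,\phi)$, where $\beta_i+2r\,p_r^{(i)}$ is decomposable.
\end{lemma}

\begin{proof}
The classes $\omega(\beta,\phi)$ form a subspace that is stable under $P_1$ and satisfies hard Lefschetz about the middle degree of $X$. So $\Lambda$ acts on it as on the cohomology of a product of $n$ Grassmannians. Then $\iota_r$ is a sum of $n$ operators of degree $2r-2>0$, one for each factor. Those of the factors other than the $i$th take $p_1^{(i)}$ to a decomposable form. We may therefore work with one Grassmannian.

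Its cohomology is the $m$th exterior power of a space with basis $u_c$, $-m\le c<m$. The monomials are the Schur classes $s_\nu$. In particular
\[
1=u_{-1}\wedge u_{-2}\wedge\dots\wedge u_{-m},\qquad p_1=u_0\wedge u_{-2}\wedge\dots\wedge u_{-m}.
\]
The operators $P_k$ and $\Lambda$ are the derivations given by $P_ku_c=u_{c+k}$ and $\Lambda u_c=(m^2-c^2)u_{c-1}$, where $u_c=0$ outside the range. Hence
\[
\iota_ru_c=-r(2c+r)\,u_{c+r-1}.
\]
Modulo decomposables, a Schur class of degree $r$ equals $(-1)^lp_r/r$ if its diagram is the hook $(r-l,1^l)$, and is zero otherwise. Only two hooks occur in $\iota_rp_1$. Moving $u_0$ gives $-r^2s_{(r)}$, and moving $u_{-r}$ gives $(-1)^{r}r^2s_{(1^r)}$. Each contributes $-r\,p_r$.
\end{proof}

\section{Extensions at the deepest cusps}\label{sect:5}

Let $1\le r\le\gamma$. By Proposition \ref{prop:motive}, the complexified real Deligne cohomology of $\sM(r)$ is
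\[
\sM_\CC/(\Fil^r+\overline{\Fil}{}^r)=\sM^{0,0},
\]
which has dimension $n$. This is also the order of the zero of $L(s,\sigma\times\sigma^\vee)$ at $1-r$, since its gamma factor is $\prod_{i,j}\Gamma_\CC(s+|a_i-a_j|)$.

The regulator $\reg:\Ext^1(\one,\sM(r))\to\sM^{0,0}$ has, up to a rational factor, the following description. View an element $e$ as an extension of $\sN(1-r)$ by $\sT$. An element $y$ of $(\sM^\vee)^{0,0}$, tensored with a generator of $\sT$, has a unique lift that respects $\Fil$ and a unique lift that respects $\overline{\Fil}$. Their difference is $\langle\reg(e),y\rangle$ times that generator. For a subspace $\Kcal\subseteq\Ext^1(\one,\sM(r))$ with basis $e_1,\dots,e_n$, let $\vol(\Kcal)$ be the square root of the Gram determinant of the $\reg(e_i)$ for the Hodge metric of $\sM$.

\begin{theorem}\label{thm:main}
Let $\sigma$ be polarized, let $2\le r\le m\le\gamma/2$, and let $\sM$ be the adjoint motive of Proposition \ref{prop:motive}. There is a $\Qb$-subspace $\Kcal_r\subseteq\Ext^1(\one,\sM(r))$ of dimension $n$ with the following properties.
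\begin{enumerate}
\item[(i)] The regulator maps $\Kcal_r\otimes\CC$ isomorphically onto $\sM^{0,0}$.
\item[(ii)] We have $\vol(\Kcal_r)\sim R_r$, and formula \eqref{eq:main} holds.
\item[(iii)] There are a smooth projective variety $\bar A'$ over $F$ and a morphism of motives $H^{2c-2r}(\bar A')(c)\to\sM(r)$ such that $\Kcal_r$ lies in the image of $K_{2r-1}(\bar A')^{(c)}\otimes\Qb$ under the resulting Abel--Jacobi map.
\end{enumerate}
\end{theorem}

\subsection*{The motive of the cusps}
Let $Z\subset X^\bb$ be the set of zero-dimensional strata. These belong to the Siegel parabolic subgroup $P=MN$ of $\GU$, with $M=\GL_{nm/F}\times\mathbb G_m$. Let $H^\pt_\infty=H^\pt(Z;Rj_*V)$ be the cohomology of a punctured neighborhood of $Z$, and let $H^\pt(X,\infty)$ be the cohomology of $X$ relative to that neighborhood. We have an exact sequence of motives
\begin{equation}\label{eq:les}
H^{k-1}(X;V)\to H^{k-1}_\infty\xrightarrow{\ \partial\ }H^k(X,\infty)\to H^k(X;V)\to H^k_\infty .
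\end{equation}

The motive $H^\pt_\infty$ is mixed Artin--Tate. To see this, let $A\to X$ be a power of the universal abelian scheme from which a Tate twist of $V$ is cut out. Let $\bar A\to X^\bb$ be a smooth projective toroidal compactification with simple normal crossings \cite{La}. Over $Z$ the abelian scheme degenerates totally, and so the part of $\bar A$ over $Z$ is a union of strata that become split tori over a number field. On each of them the direct image of the unit motive of $A$ is an iterated extension of Tate motives. Proper base change then shows that $R\Gamma(Z;Rj_*V)$ is Artin--Tate, even as a Voevodsky motive.

By the theorems of Pink \cite{Pi} and Burgos--Wildeshaus \cite{BW}, the limit of $H^\pt_\infty$ over all levels is induced from the cohomology of the locally symmetric space of $M$ with values in $H^\pt(\nf,V)$. The latter is the summand of $H^\pt_\infty$ supported on the cusps in the image of $P(\AA_f)$. The weight and the Galois action on it are given by the factor $\mathbb G_m$ of $M$: the weight by its action on $H^\pt(\nf,V)$, and the Galois action by its adelic action and the reciprocity law.

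Let $\sB^\pt$ be the direct summand of this motive on which the center of $M(\AA_f)$ acts as it does on the constant term of $\Pi$. Then $\sB^\pt$ is pure of a single weight, and Galois acts on it through a single character.

Fix an algebraic $\phi\in\Pi_f$ whose constant term along $P$ has a nonzero value $\phi_1\in\Sigma_{m,f}$ at the identity. We take the level small enough to fix $\phi$, and we use $\phi$ to embed $IH^\pt[\Pi_f]$ in $IH^\pt$.

\begin{lemma}\label{lem:boundary}
The class $x=[\omega(1,\phi)]$ is an algebraic generator of $\sT$. The motive $\sT$ is Artin--Tate and every $\sB^k$ is a sum of copies of it. For $2\le r\le m$, the map $\beta\mapsto[\omega_P(\beta,\phi)]$, followed by the projection on $\sB^\pt$, is an algebraic embedding $\af_r\to\sB^{q+2r-1}_\CC$.
\end{lemma}

Here a form on the cone of positive hermitian matrices is viewed as a form on the hermitian upper half space, by taking for $Y$ the imaginary part.

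\begin{proof}
By Proposition \ref{prop:local}(iii), for $\beta=1$ or $\beta\in\af_r$ the class in $\sB^\pt$ is that of $\omega(\beta,\phi_1)$ on $\Ycal_m$, times an algebraic character. For $\beta=1$ it is algebraic and nonzero, by Proposition \ref{prop:model} and Lemma \ref{lem:inj}. So $\sT$ embeds in $\sB^q$ and $x$ is algebraic. A pure Artin--Tate motive is determined by its Galois representation, which gives the second assertion. The third is Theorem \ref{thm:borel}.
\end{proof}

We write $(t,t)$ for the Hodge type of $\sT$. The case $m=1$ of the lemma evaluates the constant in Theorem \ref{thm:borel}.

\begin{lemma}\label{lem:period}
We have $L^*(1)/\varpi(\sigma)\sim\pi^{-n(n+3)/2}L^-(1)L^+(2)$.
\end{lemma}

\begin{proof}
Take $m=1$, so that $\dim X-q=n$. The intersection number $\int x\wedge\bar x\wedge c_1(\Ecal)^n$ is algebraic. The class $x$ is primitive, and $2\pi c_1(\Ecal)$ is the K\"ahler form of an invariant metric defined over $\Qb$. By the Hodge--Riemann relations the intersection number is therefore a nonzero algebraic multiple of $\pi^{-n}\varpi(\Pi)$. So $\varpi(\Pi)\sim\pi^n$, and we apply Lemma \ref{lem:norm}.
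\end{proof}

\subsection*{Two transgressions of a Chern form}
Near a cusp a Chern form has one primitive that respects the Hodge filtration and another that respects the conjugate filtration. They differ by a Borel form. This is the real form of the Cheeger--Simons computation in \cite[\S5]{L1}.

\begin{lemma}\label{lem:cs}
There is a nonzero rational number $\epsilon_r$ with the following property. Let $\beta$ be a $J$-invariant form of degree $2r$ that equals $\sum_i\xi_ip_r^{(i)}$ modulo decomposables. Then there are $P_J$-invariant forms $\alpha\in\Fil^r$ and $\alpha'\in\overline{\Fil}{}^r$ on $\XX_J$ such that $d\alpha=d\alpha'=\beta$ and
\[
\alpha-\alpha'-\epsilon_r\sum_i\xi_ib_r^{(i)}
\]
is the differential of a $P_J$-invariant form.
\end{lemma}

\begin{proof}
First let $\beta=p_r$ on one factor. On the hermitian upper half space the Hodge bundle has a holomorphic frame on which the Siegel parabolic subgroup acts by constant matrices. In this frame the metric is $Y$, up to a transposition that affects only signs. We have three connections that are invariant under this subgroup:
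\[
\nabla_0=d,\qquad\nabla=d+Y^{-1}\partial Y,\qquad\nabla_1=d+Y^{-1}dY .
\]
The middle one is the metric connection and the other two are flat.

If $\nabla'$ is flat and $\nabla''=\nabla'+\theta$ has curvature $\Theta''$, the Chern--Simons form
\[
\cs(\nabla',\nabla'')=(-1)^rr\int_0^1\Tr\big(\theta\wedge(s\Theta''+(s^2-s)\theta^2)^{r-1}\big)\,ds
\]
has differential $\Tr(-\Theta'')^r$. Put $\alpha=\cs(\nabla_0,\nabla)$ and $\alpha'=\cs(\nabla_1,\nabla)$. In the first $\theta$ has type $(1,0)$ and in the second type $(0,1)$, while $\Theta$ has type $(1,1)$. So $\alpha\in\Fil^r$ and $\alpha'\in\overline{\Fil}{}^r$. Integration over the triangle spanned by the three connections shows that $\alpha-\alpha'$ differs by the differential of an invariant form from
\[
\cs(\nabla_0,\nabla_1)=-\frac{r!\,(r-1)!}{(2r-1)!}\,b_r .
\]

A decomposable form is a sum of terms $p_k^{(i)}\wedge\beta'$, with $\beta'$ a $J$-invariant form of type $(r-k,r-k)$ and $0<k<r$. For such a term, multiply the two primitives of $p_k^{(i)}$ by $\beta'$. Their difference is then the product of a closed form with $\beta'$. It is exact, because $\beta'$ is a polynomial in power sums without constant term and so has a $P_J$-invariant primitive.
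\end{proof}

\begin{lemma}\label{lem:hodge}
Let $\omega$ be a closed $V$-valued automorphic $k$-form on $X$. Let $\eta$ be an automorphic form on $P(\QQ)N(\AA)\bs\GU(\AA)$ whose differential is the constant term $\omega_P$. Then the pair defines a lift $[\omega,\eta]\in H^k(X,\infty)$ of $[\omega]$, and $[\omega,\eta]-[\omega,\eta']=\pm\partial[\eta-\eta']$. If $\omega$ and $\eta$ lie in $\Fil^p$, then so does $[\omega,\eta]$. The same holds for $\overline{\Fil}{}^p$.
\end{lemma}

\begin{proof}
Choose a smooth toroidal compactification of $X$ whose boundary is a simple normal crossing divisor $D=D_\infty+D'$, with $D_\infty$ the preimage of $Z$. Near a boundary point, let the branches of $D$ be $z_a=0$ and put $l_a=-\log|z_a|$. Let $l$ be the sum of all $l_a$, and $l_\infty$ the sum over the branches of $D_\infty$. Near a point of $D_\infty$ the imaginary part $Y$ in the upper half space equals $\sum_al_aY_a$ up to a bounded term. Here $Y_a$ is positive semidefinite, and it is definite for a branch of $D_\infty$. So the smallest eigenvalue of $Y$ is at least a constant times $l_\infty$.

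We write forms in a logarithmic frame, using the canonical extension of $V$. Such a frame and an invariant one differ by matrices that grow at most like a power of $l$. Call a form \emph{admissible} if its coefficients and each of their logarithmic derivatives satisfy, for some $b$, the bound $O(l^b)$ near $D$ and the bounds $O(l_\infty^{-a}l^b)$ for all $a$ near $D_\infty$. The Poincar\'e lemma holds for admissible forms: one integrates from infinity in the variables $l_a$ of $D_\infty$ and from a finite point in the others. So they compute $H^\pt(X,\infty)$.

The forms $\omega_P$ and $\eta$ descend to a punctured neighborhood of $Z$, where they have moderate growth, as has $\omega$. We claim that $\omega-\omega_P$ is admissible there. The group $N$ is abelian. In an invariant frame its constant vector fields have length at most a constant times the inverse of the smallest eigenvalue of $Y$. An automorphic form has uniform moderate growth, so its derivatives of order $a$ along $N$ are $O(l_\infty^{-a}l^b)$, with $b$ independent of $a$. A function of mean zero on a compact torus is bounded in terms of its derivatives of any given order. The same reasoning applies to the derivatives of $\omega$, and the claim follows.

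Let $\varphi$ be a smooth function on the compactification that is supported in this neighborhood and equals $1$ near $D_\infty$. Then $\omega-d(\varphi\eta)$ is closed and admissible, and we let $[\omega,\eta]$ be its class. Changing $\eta$ to $\eta'$ changes this form by $d\varphi\wedge(\eta-\eta')$, which represents the coboundary.

The dual of $H^\pt(X,\infty)$ is computed, with its Hodge filtration, by the smooth logarithmic forms with values in the canonical extension of $V^\vee$ twisted by $\mathcal O(-D')$ \cite[\S3]{Sa}. These forms have moderate growth along $D_\infty$ and decay exponentially in the variables $l_a$ of $D'$. So they can be integrated against admissible forms, Stokes' theorem holds, and the integral is the duality pairing. If $\omega$ and $\eta$ lie in $\Fil^p$, then so does $\omega-d(\varphi\eta)$. For reasons of type it pairs to zero with the step of the dual filtration that is the annihilator of $\Fil^pH^k(X,\infty)$. Hence its class lies in $\Fil^p$. Complex conjugation gives the last assertion.
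\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}
Put $k=q+2r$ and consider the morphism of motives
\[
f:\ \sN(1-r)\xrightarrow{\ \iota_r\ }IH^k\longrightarrow H^k(X;V).
\]
Its composite with the restriction to $H^k_\infty$ is zero. Indeed, the target is mixed Tate as a Hodge structure, so only the part of the source of type $(t+r,t+r)$ could survive. By Proposition \ref{prop:motive} and Lemma \ref{lem:comm}, $f$ maps this part to the span of the classes $\omega(\beta_i,\phi)$. Their constant terms are exact, by Lemma \ref{lem:cs} and Proposition \ref{prop:local}. So the pull-back of \eqref{eq:les} along $f$ is an extension of $\sN(1-r)$ by the cokernel of $H^{k-1}(X;V)\to H^{k-1}_\infty$.

By Lemma \ref{lem:boundary} we can choose an algebraic linear retraction of $\sB^{k-1}_\CC$ onto $\af_r$. An algebraic linear form $z$ on $\af_r$ then extends to $\sB^{k-1}_\CC$. By the same lemma, $\xi\mapsto z(\xi)x$ is a morphism of motives
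\[
z:\ H_\infty^{k-1}\longrightarrow\sB^{k-1}\longrightarrow\sT .
\]
If $V$ has weight $w$, then $\sT$ has weight $w+q$ and $H^{k-1}(X;V)$ has weights at least $w+k-1$. So $z$ vanishes on the image of the latter. We push our extension out along $z$ and obtain
\[
e_z\in\Ext^1(\sN(1-r),\sT)=\Ext^1(\one,\sM(r)).
\]
This depends linearly on $z$, and we let $\Kcal_r$ be the space of all $e_z$.

We compute its regulator. Let $\alpha_i$ and $\alpha_i'$ be the primitives of $\beta_i$ given by Lemma \ref{lem:cs}. By Proposition \ref{prop:local} and Lemma \ref{lem:hodge}, the classes
\[
[\omega(\beta_i,\phi),\omega_P(\pm\alpha_i,\phi)]\quad\text{and}\quad[\omega(\beta_i,\phi),\omega_P(\pm\alpha_i',\phi)],
\]
with the sign $(-1)^q$, lift $f\omega(p_1^{(i)},\phi)$ to $\Fil^{t+r}$ and to $\overline{\Fil}{}^{t+r}$ respectively. Their difference is $\pm2r\epsilon_r\,\partial[\omega_P(b_r^{(i)},\phi)]$. Therefore
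\[
\langle\reg(e_z),y_i\rangle=\pm2r\epsilon_r\,z(b_r^{(i)}).
\]
As $z$ runs through an algebraic basis of the dual of $\af_r$, the matrix $(z(b_r^{(i)}))$ has determinant $R_r\ne0$. This proves (i). The $y_i$ are orthogonal and have algebraic lengths, so $\vol(\Kcal_r)\sim|R_r|$. By Theorem \ref{thm:borel}, $R_r$ is an algebraic multiple of a real number, and so $|R_r|\sim R_r$.

Theorem \ref{thm:borel} and Lemma \ref{lem:period} now give
\[
L(r)\sim\pi^{n^2(r-1)-n(n+3)/2}\,L^-(1)L^+(2)\,\vol(\Kcal_r).
\]
The functional equation gives $L^*(1-r,\sigma\times\sigma^\vee)\sim\pi^{-n^2(2r-1)}L(r)$. Since $n^2+n(n+3)/2=3n(n+1)/2$, we obtain \eqref{eq:main}. This proves (ii).

For (iii), recall that $R\Gamma(Z;Rj_*V)$ is an Artin--Tate object among Voevodsky motives. Over a number field such an object is the sum of its shifted cohomology objects, and realization is fully faithful on these \cite[\S\S1--2]{DG}. So $z$ lifts to a morphism of Voevodsky motives $R\Gamma(Z;Rj_*V)\to\sT[1-k]$. Let $V$ be cut out of the relative cohomology of $A$ in degree $a$, twisted by $b$. We get a composite
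\[
\zeta:\ R\Gamma(\bar A)(b)[a]\to R\Gamma(X;V)\to R\Gamma(Z;Rj_*V)\to\sT[1-k].
\]
Let $F'/F$ be a finite extension over which $\sT$ becomes $\one(-t)$, and put $\bar A'=\bar A\otimes F'$. Since $a-2b+k=2t+2r$, Poincar\'e duality makes $\zeta$ an element of $K_{2r-1}(\bar A')^{(c)}\otimes\Qb$, with $c=\dim A-t-b$.

The image of $f$ lies in the lowest weight part of $H^k(X;V)$, which is a quotient of the pure motive $H^{k+a}(\bar A)(b)$. So $f$ lifts to a morphism $\tilde f:\sN(1-r)\to H^{k+a}(\bar A)(b)$, and the transpose of $\tilde f$ gives the morphism asked for in (iii). In the derived category of Nori motives $R\Gamma(\bar A)$ is the sum of its cohomology objects, by hard Lefschetz. The image of $\zeta$ under the Abel--Jacobi map is thus the composite
\[
\sN(1-r)[-k]\to R\Gamma(X;V)\to R\Gamma(Z;Rj_*V)\to\sT[1-k].
\]
Its first arrow induces $f$ on cohomology. Up to sign it is therefore the class of the extension obtained from \eqref{eq:les} by pulling back along $f$ and pushing out along $z$, which is $e_z$. \qed

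\begin{cremarks}
Let us say precisely how far Theorem \ref{thm:main} is from Beilinson's conjecture. In our range $\Fil^r\sM=\Fil^1\sM$. The conjecture therefore predicts that
\[
\pi^{n^2(r-1)}L^*(1-r,\sigma\times\sigma^\vee)/\vol(\Kcal_r)
\]
is independent of $r$ up to an algebraic factor, and that it is the covolume of the de Rham structure on $\Fil^1\sM$. We have proved the independence, and we have evaluated this number as a product of two normalized critical values. We have not identified it with the de Rham period. That is a statement about pure motives, namely the product of two cases of Deligne's conjecture. Nor have we shown that our classes are integral at the bad primes, or that there are no further classes. Our formulas hold up to $\Qb^\times$ only.

The hypotheses can be met for every $n$ and $r$. Let $g$ be a newform of weight $k$ and trivial character, without complex multiplication. The base change to $F$ of $\Sym^{n-1}g$ is cuspidal \cite{NT} and conjugate self-dual, and it has $\gamma=k-1$. For Ramanujan's $\Delta$, for instance, the theorem applies at $s=-1,-2,-3,-4$, for every $n$ and every $F$.

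The restriction $2r\le\gamma$ enters twice. The coproduct of Section \ref{sect:3} needs $\Sigma_{2r}$ to be cohomological, and Section \ref{sect:4} needs the same of the parameter $\sigma\boxtimes[2r]$. Once $r$ exceeds $\gamma$, Deligne cohomology involves Hodge types other than $(0,0)$, and the invariant forms on $\XX_J$ can no longer account for all of it. We do not know whether the remaining extensions occur in the cohomology of a Shimura variety.
\end{cremarks}

\end{document}
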